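\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\LIM}{LIM}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}

\begin{document}
\title{Mapping class groups are bolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that mapping class groups, and all colorable hierarchically
hyperbolic groups, have left-invariant metrics that are quasi-isometric to
word metrics and bolic in the sense of Kasparov and Skandalis. In these
metrics the CAT(0) inequality between a vertex of a triangle and the opposite
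side holds up to a constant.
\end{abstract}

\maketitle

\setlength\parskip{\smallskipamount}
\setlength\parindent{0pt}

\section{Introduction}

The mapping class group $\Mod(S)$ of a surface of finite type behaves in many
ways like a group of nonpositive curvature, but in genus at least $3$ it is
neither Gromov hyperbolic nor CAT(0) \cite{KL}. Kasparov and Skandalis
\cite{KS} introduced bolic spaces as a common generalization of these two
geometries, and proved the Novikov Conjecture for groups acting properly on
weakly geodesic bolic spaces of bounded geometry. This raises the problem of
whether $\Mod(S)$ is bolic for a suitable invariant metric. In this paper we
show that it is, and that the same holds for Teichm\"uller space and for
every colorable hierarchically hyperbolic group.

Several other forms of nonpositive curvature are known for $\Mod(S)$. It acts
properly on a finite product of hyperbolic spaces \cite{BBF}, but the action
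is not cobounded and the product does not have bounded geometry. It is
quasi-isometric to a CAT(0) cube complex \cite{Pe}, but not equivariantly. It
acts properly and coboundedly on an injective space \cite{HHP1}, but that
geometry is modelled on $\ell^\infty$ and has no uniform convexity. The
closest result is due to Durham, Minsky and Sisto \cite{DMS}. They construct
an invariant metric that is asymptotically CAT(0) in the sense of Kar
\cite{Ka}: triangles of diameter $T$ satisfy the CAT(0) inequality with an
error of order $\sqrt T$. Bolicity asks for an error that does not depend on
$T$. We use the metric of \cite{DMS}, changed by a bounded amount, and the
stable cubulation theorem of that paper is our only input from hierarchical
hyperbolicity.

Our approach comes from the work of Buckley and Falk \cite{BF} on rough
CAT(0) spaces, in which comparison inequalities hold up to an additive
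constant. They distinguish the comparison of two arbitrary points of a
triangle from the \emph{weak} comparison of a vertex with a point on the
opposite side, and they identify bolicity with the midpoint case of the
latter. They also point out the basic difficulty: even in the Euclidean
plane, a path that is geodesic up to a bounded error can stray a distance of
order $\sqrt T$ from the segment. So it is not enough to know, as one does
from \cite{DMS}, that each triple $x,y,z$ has a CAT(0) model with a bounded
error in distances. The midpoint of $x$ and $y$ has to be chosen before $z$
is known, and it really can move an unbounded distance when the model is
changed by a single hyperplane (Example~\ref{X:third}).

In Section~\ref{S:bolic} we get around this by keeping the midpoint and
changing the model. For each $z$ we build a CAT(0) model of $x,y,z$ that
contains the given model of $x,y$ as a convex subcomplex, with no error at
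all. This proves the weak comparison with a bounded error
(Theorem~\ref{T:main}). Bolicity and the rough $4$-point condition of
\cite{BF} follow (Corollary~\ref{C:bolic}).

In Section~\ref{S:stable} we determine how far a geodesic can move when a
hyperplane is deleted. We deduce that, for our paths, the comparison of two
arbitrary points holds with an error of order $T^{1/3}$ in general, and with
a bounded error in rank $2$ (Theorem~\ref{T:two}). Section~\ref{S:examples}
contains the applications to surfaces. It also explains why, in genus at
least $3$, bolicity cannot be improved to the strong bolicity used by
Lafforgue \cite{La}.

\section{Preliminaries}

\begin{defn}[\cite{KS}]\label{D:bolic}
Let $\delta>0$. A metric space $(X,d)$ is \emph{$\delta$-bolic} if the
following two conditions hold.
\begin{itemize}
\item[(B1)] For every $r>0$ there is $R>0$ such that
$$ d(x,w)+d(y,z)\le d(x,z)+d(y,w)+2\delta $$
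whenever $d(x,y)+d(z,w)\le r$ and $d(x,z)+d(y,w)\ge R$.
\item[(B2)] There is a map $m:X\times X\to X$ such that, for all $x,y,z$,
$$ 2d(m(x,y),z)\le\sqrt{2d(x,z)^2+2d(y,z)^2-d(x,y)^2}+4\delta . $$
\end{itemize}
It is \emph{weakly $\delta$-geodesic} if, for all $x,y$ and
$0\le t\le d(x,y)$, some point $a$ satisfies $d(x,a)\le t+\delta$ and
$d(a,y)\le d(x,y)-t+\delta$. We omit $\delta$ when its value does not matter.
\end{defn}

Bucher and Karlsson \cite{BK} showed that (B2) is the essential condition.
Distances in CAT(0) spaces, including $\R^2$, are written $|p-q|$.

\begin{defn}[\cite{BF}]
A metric space satisfies the \emph{rough $4$-point condition} if there is a
constant $C$ with the following property. For any points $x_1,\dots,x_4$
there are $\bar x_1,\dots,\bar x_4\in\R^2$ with
$d(x_i,x_{i+1})=|\bar x_i-\bar x_{i+1}|$ for all $i$ modulo $4$, and with
$$ d(x_1,x_3)\le|\bar x_1-\bar x_3|,\qquad
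   d(x_2,x_4)\le|\bar x_2-\bar x_4|+C . $$
\end{defn}

We refer to \cite{BH} for CAT(0) spaces. Geodesics have constant speed and,
unless stated otherwise, domain $[0,1]$. If $\gamma$ is the geodesic from $x$
to $y$ in a CAT(0) space, then
\begin{equation}\label{E:CN}
|z-\gamma(t)|^2\le(1-t)|z-x|^2+t|z-y|^2-t(1-t)|x-y|^2 ,
\end{equation}
with equality in $\R^2$.

We need some standard facts about CAT(0) cube complexes; see \cite{Ro}. Their
vertex sets are precisely the median algebras with finite intervals.
Hyperplanes correspond to \emph{walls}, that is, partitions into two nonempty
convex sets, and every wall is the only wall separating some pair of
vertices. A convex subcomplex $R\subset R'$ is isometrically embedded for the
CAT(0) metrics. There is a median retraction from the vertices of $R'$ onto
those of $R$, called the \emph{gate map}, and it does not move any vertex
across a hyperplane that meets $R$.

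To \emph{delete} a set of hyperplanes is to collapse the edges dual to them.
This gives a surjection $\eta:Q\to R$ onto a CAT(0) cube complex, which is a
median map on vertices and does not affect which of the other hyperplanes
cross. If at most $N$ hyperplanes are deleted, we call $\eta$ an
\emph{$N$-deletion}. In that case \cite[Section 3.1]{DMS}
\begin{equation}\label{E:del}
|p-q|-N\le|\eta p-\eta q|\le|p-q|,\qquad p,q\in Q .
\end{equation}

For hierarchically hyperbolic spaces we refer to \cite{BHS}. Let a group $G$
act on such a space $(X,d_X)$ by isometries that are automorphisms of the
structure. Then $X$ is \emph{$G$-colorable} if its domains fall into finitely
many families, permuted by $G$, each consisting of pairwise transverse
domains. By the \emph{rank} $\nu$ we mean the largest number of pairwise
orthogonal domains. A colorable hierarchically hyperbolic group is an example
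with $X=G$ and $d_X$ a word metric. We use these notions only through the
following result, which is the part that we need of the theorem in
\cite[Section 2.2]{DMS}, for sets of at most five points.

\begin{thm}[Durham--Minsky--Sisto]\label{T:DMS}
Let $X$ be a $G$-colorable hierarchically hyperbolic space of rank $\nu$.
There are constants $K,N\ge1$ for which the following holds. To each
$F\subset X$ with $1\le|F|\le5$ one can assign a CAT(0) cube complex $Q_F$ of
dimension at most $\nu$, a $(K,K)$-quasi-isometric embedding
$\Phi_F:Q_F\to X$, and a map $\psi_F$ from $F$ to the vertices of $Q_F$, such
that $d_X(\Phi_F\psi_Fx,x)\le K$ for $x\in F$.

Moreover, if $F,F'$ are two such sets and $gF\subset F'$ for some $g\in G$,
then there are $N$-deletions $\eta:Q_F\to R$ and $\eta':Q_{F'}\to R'$, where
$R$ is a convex subcomplex of $R'$, and a $(K,K)$-quasi-isometric embedding
$\Phi':R'\to X$, such that
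\begin{enumerate}
\item[(a)] $\eta\psi_F(x)=\eta'\psi_{F'}(gx)$ for all $x\in F$;
\item[(b)] $\Phi'\eta$ is within distance $K$ of $g\Phi_F$, and $\Phi'\eta'$
is within distance $K$ of $\Phi_{F'}$.
\end{enumerate}
\end{thm}

In the next two sections, $X$, $G$, $K$, $N$ and $\nu$ are as in this
theorem. Constants called $C$, and those implicit in $O(\cdot)$, depend only
on $K$, $N$ and $\nu$.

\section{Bolic metrics: main results}\label{S:bolic}

In this section we prove the following theorem and its corollary.

\begin{thm}\label{T:main}
Let $X$ be a $G$-colorable hierarchically hyperbolic space. There is a
$G$-invariant metric $d$ on $X$ for which the identity $(X,d_X)\to(X,d)$ is a
quasi-isometry, and there is a $G$-invariant family of maps $[0,1]\to X$,
called standard paths, that joins every pair of points and has the following
properties. If $\sigma$ is a standard path from $x$ to $y$, then for all
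$s,t\in[0,1]$ and all $z\in X$,
\begin{enumerate}
\item[(a)] $\big|\,d(\sigma(s),\sigma(t))-|s-t|\,d(x,y)\,\big|\le C$;
\item[(b)] $d(z,\sigma(t))\le
\sqrt{(1-t)\,d(z,x)^2+t\,d(z,y)^2-t(1-t)\,d(x,y)^2}+C$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:bolic}
The space $(X,d)$ is bolic and weakly geodesic, and it satisfies the rough
$4$-point condition.
\end{cor}

Part (b) of the theorem is the weak rough CAT(0) inequality of \cite{BF},
with standard paths in place of short segments.

We first define the metric and the paths, following \cite{DMS}. For
$F=\{x,y\}$ put $\rho(x,y)=|\psi_Fx-\psi_Fy|$, and let
$$ d_0(x,y)=\sup_{g\in G}\rho(gx,gy),\qquad
d(x,y)=\begin{cases}d_0(x,y)+6N,&x\ne y,\\ 0,&x=y.\end{cases} $$
Given $x,y\in X$ and $g\in G$, let $F=\{g^{-1}x,g^{-1}y\}$ and let $\gamma$
be the geodesic in $Q_F$ from $\psi_F(g^{-1}x)$ to $\psi_F(g^{-1}y)$. The
associated \emph{standard path} is given by $\sigma(0)=x$, $\sigma(1)=y$ and
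\begin{equation}\label{E:path}
\sigma(t)=g\Phi_F\gamma(t),\qquad 0<t<1 .
\end{equation}
This formula also holds for $t=0,1$, up to a $d_X$-distance $K$.

The proof of the theorem uses three lemmas. The first is essentially in
\cite{DMS}; we prove it because we need the constant in \eqref{E:vertices}.

\begin{lem}\label{L:metric}
The function $d$ is a $G$-invariant metric, and the identity
$(X,d_X)\to(X,d)$ is a quasi-isometry. If $|F|\le5$, then
\begin{equation}\label{E:vertices}
\big|\,d_0(x,y)-|\psi_Fx-\psi_Fy|\,\big|\le N,\qquad x,y\in F .
\end{equation}
If $|F|\le3$, then
\begin{equation}\label{E:rough}
d(\Phi_Fp,\Phi_Fq)=|p-q|+O(1),\qquad p,q\in Q_F .
\end{equation}
\end{lem}

\begin{proof}
Let $x,y\in F$ and $g\in G$, and apply Theorem~\ref{T:DMS} to the inclusion
$g^{-1}\{gx,gy\}\subset F$. By part (a) of that theorem and \eqref{E:del},
the numbers $\rho(gx,gy)$ and $|\psi_Fx-\psi_Fy|$ both exceed one and the
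same distance in $R'$ by an amount in $[0,N]$. This gives \eqref{E:vertices},
and in particular $d_0$ is finite.

By \eqref{E:vertices} for triples, $d_0$ satisfies the triangle inequality up
to an error of $3N$. Hence $d$ is a metric, and it is invariant by
construction. It is quasi-isometric to $d_X$ by \eqref{E:vertices} for pairs,
since the maps $\Phi_F$ are uniform quasi-isometric embeddings.

For \eqref{E:rough}, let $a=\Phi_Fp$ and $b=\Phi_Fq$, and apply
Theorem~\ref{T:DMS} to $F\subset F'=F\cup\{a,b\}$. The map $\Phi'$ sends both
$\eta p$ and $\eta'\psi_{F'}a$ to within $2K$ of $a$, so these two points are
at distance $O(1)$ in $R'$. The same holds for $\eta q$ and
$\eta'\psi_{F'}b$. By \eqref{E:del}, we get
$|p-q|=|\psi_{F'}a-\psi_{F'}b|+O(1)$, and \eqref{E:vertices} finishes the
proof.
\end{proof}

The second lemma is the main point. Theorem~\ref{T:DMS} embeds $Q_F$ in a
larger model only after some of its hyperplanes have been deleted. We put
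them back, extending them across the larger model. For one hyperplane, this
operation is a convex expansion in the sense of Mulder \cite{Mu}.

\begin{lem}\label{L:undo}
Let $\eta:Q\to R$ be an $N$-deletion, and let $R$ be a convex subcomplex of a
CAT(0) cube complex $R'$. Then $Q$ is a convex subcomplex of a CAT(0) cube
complex $M$ for which $\eta$ extends to an $N$-deletion $\pi:M\to R'$.
\end{lem}

\begin{proof}
We identify each complex with its median algebra of vertices. Let
$\mathfrak g:R'\to R$ be the gate map, and put
$$ M=\{(q,r)\in Q\times R':\ \eta(q)=\mathfrak g(r)\},\qquad \pi(q,r)=r . $$
Since $\eta$ and $\mathfrak g$ are median maps, $M$ is a median subalgebra of
$Q\times R'$. Its intervals are finite, so it is the vertex set of a CAT(0)
cube complex. The median map $\pi$ is onto because $\eta$ is onto.

The map $q\mapsto(q,\eta(q))$ is a median isomorphism from $Q$ onto
$\pi^{-1}(R)$, and this set is convex in $M$ because $R$ is convex in $R'$.
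We may thus regard $Q$ as a convex subcomplex of $M$, and then $\pi|_Q=\eta$.

It remains to count walls. A wall of $M$ is the only one separating some pair
of vertices. This pair is also separated by the pullback of a wall of $Q$ or
of $R'$, so every wall of $M$ is such a pullback. A wall of $Q$ that is not
deleted by $\eta$ comes from a wall of $R$, and hence from a wall of $R'$
that meets $R$. Since $\mathfrak g$ moves no vertex across the latter, these
walls of $Q$ and $R'$ have the same pullback to $M$. So all but at most $N$
walls of $M$ are pulled back from $R'$. Two vertices have the same image
under $\pi$ exactly when no wall pulled back from $R'$ separates them. Thus
$\pi$ is the deletion of the remaining walls.
\end{proof}

A bounded change in the side lengths of a thin Euclidean triangle can change
its height by an unbounded amount. The third lemma shows that the changes we
shall meet can only help. This is the reason for the term $6N$ in the
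definition of $d$.

\begin{lem}\label{L:hair}
Let $x_1,x_2,x_3$ be points of a CAT(0) space and let
$\bar x_1,\bar x_2,\bar x_3\in\R^2$. Suppose that the three numbers
$e_{ij}=|\bar x_i-\bar x_j|-|x_i-x_j|$ lie in $[0,8N]$, and that each is at
most the sum of the other two. Let $u,v$ be points on the sides of the
geodesic triangle $x_1x_2x_3$, and let $\bar u,\bar v$ divide the
corresponding sides of $\bar x_1\bar x_2\bar x_3$ in the same ratios. Then
$|u-v|\le|\bar u-\bar v|+16N$.
\end{lem}

\begin{proof}
We can write $e_{ij}=l_i+l_j$ with $0\le l_i\le8N$. Attach a segment of
length $l_i$ to the space at $x_i$, and call its free end $x_i^+$. The new
space is CAT(0), and $\bar x_1\bar x_2\bar x_3$ is a comparison triangle for
$x_1^+x_2^+x_3^+$. The geodesic $[x_i^+,x_j^+]$ contains $[x_i,x_j]$, and the
points with parameter $t$ on these two geodesics are at distance
$|t(l_i+l_j)-l_i|\le8N$. The lemma now follows from the CAT(0) inequality.
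\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The assertions about $d$ are in Lemma~\ref{L:metric}, and (a) follows from
\eqref{E:path} and \eqref{E:rough}.

To prove (b), let $g$, $F$ and $\gamma$ be the data defining $\sigma$. Apply
Theorem~\ref{T:DMS} to $gF\subset F'=\{x,y,z\}$, and then let $\pi:M\to R'$
be given by Lemma~\ref{L:undo}. Since $Q_F$ is convex in $M$, the path
$\gamma$ is a geodesic of $M$. Its endpoints $\hat x,\hat y$ are mapped by
$\pi$ to $\eta'\psi_{F'}x$ and $\eta'\psi_{F'}y$. Choose $\hat z\in M$ with
$\pi\hat z=\eta'\psi_{F'}z$, taking $\hat z=\hat x$ if $z=x$ and
$\hat z=\hat y$ if $z=y$.

Both $\pi$ and $\eta'$ are $N$-deletions onto $R'$. By \eqref{E:del} and
\eqref{E:vertices}, the distances between $\hat x,\hat y,\hat z$ are
therefore within $2N$ of the $d_0$-distances between $x,y,z$. Let
$\bar x\bar y\bar z$ be a Euclidean triangle whose side lengths are the
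$d$-distances between $x,y,z$. If $x,y,z$ are distinct, then the numbers
$e_{ij}$ of Lemma~\ref{L:hair} all lie in $[4N,8N]$. Otherwise one of them is
zero and the other two are equal and lie in $[0,8N]$. In both cases the lemma
applies, and gives
$$ |\hat z-\gamma(t)|\le|\bar z-((1-t)\bar x+t\bar y)|+16N . $$
The first term on the right is the square root in (b).

Finally, choose $p\in Q_{F'}$ with $\eta'p=\pi\gamma(t)=\eta\gamma(t)$. By
Theorem~\ref{T:DMS}(b), $\Phi_{F'}p$ is within $O(1)$ of $\sigma(t)$. So
\eqref{E:rough} and \eqref{E:del} give
$$ d(z,\sigma(t))=|\psi_{F'}z-p|+O(1)=|\hat z-\gamma(t)|+O(1), $$
and (b) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:bolic}]
Part (a) of the theorem shows that $X$ is weakly geodesic, and part (b) gives
(B2) with $m(x,y)=\sigma(1/2)$.

For (B1), first let $x,y,z,w$ lie in a CAT(0) space, with $|x-y|+|z-w|\le r$
and $S=|x-z|+|y-w|>0$. Applying \eqref{E:CN} at the midpoint of $[x,w]$, once
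to $y$ and once to $z$, gives
$$ |x-w|^2+|y-z|^2\le|x-z|^2+|y-w|^2+|x-y|^2+|z-w|^2 . $$
Since $|x-z|$ and $|y-w|$ differ by at most $r$, the right-hand side is at
most $(S^2+3r^2)/2$. Hence $|x-w|+|y-z|\le S+3r^2/(2S)$. By
\eqref{E:vertices}, the $d$-distances between any four points of $X$ are
within $7N$ of those between four points of a CAT(0) space. So (B1) holds
with $\delta=14N+1$.

For the $4$-point condition we argue as in \cite{BF}. Place comparison
triangles for $x_1x_2x_3$ and $x_1x_4x_3$ on opposite sides of a common
segment $[\bar x_1,\bar x_3]$. Suppose that $[\bar x_2,\bar x_4]$ meets this
segment at the point with parameter $t$, and let $\sigma$ be a standard path
from $x_1$ to $x_3$. Then
$$ d(x_2,x_4)\le d(x_2,\sigma(t))+d(\sigma(t),x_4)
   \le|\bar x_2-\bar x_4|+2C . $$
If the two segments do not meet, the quadrilateral has an angle of at least
$\pi$ at $\bar x_1$ or $\bar x_3$, say at $\bar x_1$. By Alexandrov's lemma
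\cite[I.2.16]{BH}, we can straighten this angle without changing the four
sides and without decreasing $|\bar x_1-\bar x_3|$. After this,
$|\bar x_2-\bar x_4|=d(x_2,x_1)+d(x_1,x_4)\ge d(x_2,x_4)$.
\end{proof}

\section{Rough CAT(0) and stability of geodesics}\label{S:stable}

We now compare two arbitrary points of a triangle.

\begin{thm}\label{T:two}
Let $\sigma$ and $\sigma'$ be standard paths from $x$ to $y$ and from $x$ to
$z$. Let $\bar x\bar y\bar z$ be a Euclidean comparison triangle for $x,y,z$
in $(X,d)$, of diameter at most $T$, where $T\ge1$. For $s,t\in[0,1]$, let
$D$ be the distance between $(1-s)\bar x+s\bar y$ and $(1-t)\bar x+t\bar z$.
Then
$$ d(\sigma(s),\sigma'(t))\le D+C\min\{T^{1/3},\,T/D\} . $$
If $\nu\le2$, then $d(\sigma(s),\sigma'(t))\le D+C$.
\end{thm}

The proof rests on the following stability result.

\begin{prop}\label{P:stable}
Let $Q$ be a CAT(0) cube complex of dimension at most $\nu$, and let $\eta$
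be the deletion of one hyperplane $h$. Let $\gamma$ be the geodesic between
vertices $x,y$ at distance $L$, and let $\gamma'$ be the geodesic from
$\eta x$ to $\eta y$. Then, for all $t$,
\begin{enumerate}
\item[(a)] $|\eta\gamma(t)-\gamma'(t)|^3\le\sqrt\nu\,L/2$;
\item[(b)] $|\eta\gamma(t)-\gamma'(t)|\le7$ if $\nu\le2$.
\end{enumerate}
\end{prop}

Before proving it, we describe $\gamma$ in coordinates. Let $P$ be the set of
hyperplanes separating $x$ from $y$, and write $k<l$ if $k$ separates $x$
from $l$. Antichains in $P$ have at most $\nu$ elements. The smallest convex
subcomplex containing $x$ and $y$ is
$$ I=\{u\in[0,1]^P:\ u_k=1\text{ whenever }k<l\text{ and }u_l>0\}, $$
with the length metric induced by the Euclidean norm; see \cite{AOS}. This
metric is at most the $\ell^1$-distance.

A \emph{schedule} $\tau$ assigns times $0\le\tau(k^-)\le\tau(k^+)\le L$ to
each $k\in P$, in such a way that $\tau(k^+)\le\tau(l^-)$ whenever $k<l$. We
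call the symbols $k^\pm$ \emph{events}, and put
$J_k(\tau)=\tau(k^+)-\tau(k^-)$. If every $J_k(\tau)$ is positive, then
$\tau$ defines a path $[0,L]\to I$ in which $u_k$ increases linearly from $0$
to $1$ during $[\tau(k^-),\tau(k^+)]$. The energy $\int|\dot u|^2$ of this
path is $\sum_k1/J_k(\tau)$.

\begin{lem}\label{L:schedule}
Exactly one schedule minimizes $\sum_k1/J_k$, and its path is $\gamma$,
parametrized by $[0,L]$.
\end{lem}

\begin{proof}
Along $\gamma$, let $\tau(k^+)$ be the first time at which $u_k=1$, and let
$\tau(k^-)$ be the last earlier time at which $u_k=0$. This is a schedule,
and by the Cauchy--Schwarz inequality its path has no more energy than
$\gamma$. The lemma follows because $\gamma$ is the only path of least
energy, and different schedules define different paths.
\end{proof}

The same proof applies on any other time interval.

\begin{proof}[Proof of Proposition~\ref{P:stable}]
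If $h\notin P$, then $\eta$ maps $I$ isomorphically onto a convex subcomplex,
and $\eta\gamma=\gamma'$. So let $h\in P$. Then $\eta$ forgets the coordinate
$u_h$, and maps $I$ onto the analogous complex $I'$ for the poset
$P\setminus\{h\}$.

(a) Parametrize both geodesics by $[0,L]$, and let $\tau$ and $\tau'$ be
their schedules. Extend $\tau'$ to a schedule for $P$ by letting
$\tau'(h^-)=\tau'(h^+)$ be the largest of $0$ and the times $\tau'(k^+)$ with
$k<h$. Put $E=\sum_{k\ne h}1/J_k$ and $J=J_h(\tau)$. Among schedules for $P$,
the schedule $\tau'$ minimizes $E$, and $\tau$ is the only minimizer of
$E+1/J_h$. We bound $\delta=|\eta\gamma(t)-\gamma'(t)|$ in two ways.

The first bound uses an exchange argument familiar from convex network
optimization. Let $\Delta=\tau'-\tau$, let $\lambda>0$, and let $S$ be the
set of events at which $\Delta>\lambda$. Suppose that $S$ is nonempty and
contains both or neither of $h^-$ and $h^+$. For $a\in S$ and $b\notin S$ we
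have
$$ \tau(b)-\tau(a)>\tau'(b)-\tau'(a),\qquad \tau(a)<L,\qquad \tau'(a)>0 . $$
It follows that $\tau_\e=\tau+\e1_S$ and $\tau'_\e=\tau'-\e1_S$ are schedules
for small $\e>0$. In passing to them, each pair $J_k(\tau),J_k(\tau')$ either
stays fixed or moves closer together with the same sum. By convexity,
$E(\tau_\e)+E(\tau'_\e)\le E(\tau)+E(\tau')$, and so
$E(\tau_\e)\le E(\tau)$. As $J_h(\tau_\e)=J$, this contradicts the uniqueness
of $\tau$.

Thus $S$ contains exactly one of $h^-$ and $h^+$ whenever
$0<\lambda<\max\Delta$. Since $\Delta(h^-)-\Delta(h^+)=J$, we get
$\Delta\le J$. The same argument with the signs reversed gives
$\Delta\ge-J$. Hence every coordinate of $\gamma'(t)$, like every coordinate
of $\gamma(t)$, lies between the corresponding coordinates of $\gamma(t-J)$
and $\gamma(t+J)$, where $\gamma$ is extended by its endpoints outside
$[0,L]$. The path $\gamma$ has $\ell^1$-speed at most $\sqrt\nu$, so
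\begin{equation}\label{E:first}
\delta\le2\sqrt\nu\,J .
\end{equation}

For the second bound, compare $\tau$ with $(1-\e)\tau+\e\tau'$. Minimality
and convexity give
$$ E(\tau)+\frac1J\le(1-\e)E(\tau)+\e E(\tau')+\frac1{(1-\e)J}. $$
Letting $\e\to0$, we get $E(\tau)-E(\tau')\le1/J$. Here $E(\tau)$ is the
energy of $\eta\gamma$, and $E(\tau')=|\eta x-\eta y|^2/L$. For $0<t<L$ and
$p=\eta\gamma(t)$, inequality \eqref{E:CN} now gives
\begin{equation}\label{E:second}
\delta^2\le\frac{t(L-t)}L\left(\frac{|\eta x-p|^2}t+
\frac{|p-\eta y|^2}{L-t}-\frac{|\eta x-\eta y|^2}L\right)\le\frac L{4J}.
\end{equation}
The product of \eqref{E:first} and \eqref{E:second} is (a).

(b) This is the classical comparison principle for taut strings. By
Dilworth's theorem, $P$ is a disjoint union of two chains. Summing the
coordinates over each chain embeds $I$ in the $(p,q)$-plane, preserving
lengths and $\ell^1$-distances. With $n=|P|$ and $r=p+q$, the image is the
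region between two staircases,
$$ f_-(r)\le p\le f_+(r),\qquad 0\le r\le n . $$
In the same way, $I'$ is given by functions $g_\pm$ on $[0,n-1]$. The map
$\eta$ decreases one of $p,q$ by at most $1$ and fixes the other. We can
restore the value of $r$ by moving forward along a monotone path in $I'$.
Conversely, we can lift a point of $I'$ to $I$ and move backward. This shows
that $|f_\pm-g_\pm|\le1$ on $[0,n-1]$.

By Lemma~\ref{L:schedule} the two geodesics are monotone, so they are graphs
$p=f(r)$ and $p=g(r)$. The function $f$ is locally convex where $f>f_-$,
since otherwise a short chord below its graph would shorten it. Likewise $g$
is locally concave where $g<g_+$. Both conditions hold on the open set where
$f-g>1$, so $f-g$ is convex on each component of that set. Since $f-g\le1$ at
$0$ and at $n-1$, the set is empty. By symmetry, $|f-g|\le1$.

It follows that every point of $\eta\gamma$ is within distance $3$ of
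$\gamma'$. For $t\in[0,1]$, the distances from $\eta x$ to $\eta\gamma(t)$
and to $\gamma'(t)$ both lie in $[tL-1,tL]$. Hence
$|\eta\gamma(t)-\gamma'(t)|\le3+3+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:two}]
Put $\kappa=1$ if $\nu\le2$, and $\kappa=T^{1/3}$ otherwise. Let $g$, $F$ and
$\gamma$ define $\sigma$, and apply Theorem~\ref{T:DMS} to
$gF\subset F'=\{x,y,z\}$. Let $\beta$ be the geodesic in $Q_{F'}$ from
$\psi_{F'}x$ to $\psi_{F'}y$. The paths $\eta\gamma$ and $\eta'\beta$ have
the same endpoints. Applying Proposition~\ref{P:stable} to one hyperplane at
a time, we see that at every parameter both are within $O(\kappa)$ of the
geodesic of $R'$ with these endpoints. Hence $\sigma(s)$ is within
$O(\kappa)$ of $\Phi_{F'}\beta(s)$. The same holds for $\sigma'$ and the
geodesic $\beta'$ from $\psi_{F'}x$ to $\psi_{F'}z$. By \eqref{E:vertices},
Lemma~\ref{L:hair} applies in $Q_{F'}$, and with \eqref{E:rough} it gives
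$$ d(\sigma(s),\sigma'(t))\le|\beta(s)-\beta'(t)|+O(\kappa)\le D+O(\kappa). $$

For the remaining bound, let $v=\sigma'(t)$ and $\bar v=(1-t)\bar x+t\bar z$.
Theorem~\ref{T:main} gives $d(v,x)^2\le|\bar v-\bar x|^2+O(T)$ and
$d(v,y)^2\le|\bar v-\bar y|^2+O(T)$. Applying Theorem~\ref{T:main}(b) to
$\sigma$ and $v$, and using the equality case of \eqref{E:CN}, we get
$d(\sigma(s),v)^2\le D^2+O(T)$. Thus $d(\sigma(s),v)\le D+O(T/D)$.
\end{proof}

\section{Examples}\label{S:examples}

Let $S$ be an orientable surface of finite type. The group $\Mod(S)$ with a
word metric, and Teichm\"uller space with the Teichm\"uller metric, are
$\Mod(S)$-colorable hierarchically hyperbolic spaces; see \cite{BHS},
\cite{BBF} and \cite{DMS}. Corollary~\ref{C:bolic} therefore gives the result
of the title.

\begin{thm}\label{T:mcg}
The group $\Mod(S)$ has a left-invariant, weakly geodesic, bolic metric that
is quasi-isometric to its word metrics. So does every colorable
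hierarchically hyperbolic group. Teichm\"uller space has a
$\Mod(S)$-invariant, weakly geodesic, bolic metric that is quasi-isometric to
the Teichm\"uller metric.
\end{thm}

On the groups, these metrics have finite balls, so the theorem of Kasparov
and Skandalis applies directly. For $\Mod(S)$ this gives another proof of the
Novikov Conjecture, first obtained by Hamenst\"adt \cite{Ha} and Kida
\cite{Ki}. For the sphere with five punctures and the torus with two, the
rank is $2$. There Theorem~\ref{T:two} gives the full CAT(0) inequality up to
a constant.

Our next example shows that the exponent in Proposition~\ref{P:stable}(a) is
sharp, and that part (b) fails in dimension $3$. In particular,
Lemma~\ref{L:undo} cannot be replaced by a general bound on how far midpoints
move.

\begin{exa}\label{X:third}
Let $P$ consist of two chains $a_1<\dots<a_{2m}$ and $b_1<\dots<b_{2m}$ and
one more element $h$, with the further relations generated by
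$a_m<h<b_{m+1}$. The complex $I$ has dimension $3$. After deleting $h$, the
geodesic is the diagonal of a square of side $2m$, so $L=2\sqrt2\,m+O(1)$.

By symmetry, the geodesic of $I$ crosses $h$ during an interval
$[(L-J)/2,(L+J)/2]$. For a given $J$, the best schedule finishes $a_m$ at the
start of this interval and starts $b_{m+1}$ at its end. Its energy is
$$ \frac{8m^2L}{L^2-J^2}+\frac1J . $$
The minimum occurs when $16m^2LJ^3=(L^2-J^2)^2$, so $J\sim(L/2)^{1/3}$ as
$m\to\infty$. At time $(L-J)/2$, the $a$-coordinates of the two geodesics
differ by $mJ/L$, which is of order $L^{1/3}$.
\end{exa}

Lafforgue's strong bolicity \cite{La} requires (B1) for every $\delta>0$, and
the question of whether mapping class groups have it is raised in \cite{Ch}.
For metrics as in Theorem~\ref{T:mcg}, it is ruled out by the usual argument
with centralizers of Dehn twists; see \cite{KL}, \cite[II.7.26]{BH} and, for
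strongly bolic spaces, \cite{HHP2}. We claim no novelty for this argument,
and include it because our metrics are not geodesic.

\begin{prop}
If $S$ has genus at least $3$, then no left-invariant metric $d$ on $\Mod(S)$
that is quasi-isometric to a word metric via the identity satisfies (B1) for
every $\delta>0$.
\end{prop}

\begin{proof}
Suppose that $d$ does. Let $a$ be the Dehn twist about a nonseparating curve,
and let $Z$ be its centralizer. For a bounded sequence, let $\LIM$ be the
limit of its Ces\`aro means along a fixed nonprincipal ultrafilter. By (B1),
the number
$$ \chi(g)=\LIM_n\big(d(1,a^nz)-d(g,a^nz)\big) $$
does not depend on $z\in\Mod(S)$. For $g,h\in Z$, this gives
$$ \chi(gh)-\chi(g)=\LIM_n\big(d(1,a^ng^{-1})-d(h,a^ng^{-1})\big)=\chi(h). $$
So $\chi:Z\to\R$ is a homomorphism. Also $\chi(a)=\lim d(1,a^n)/n>0$, since
Dehn twists are undistorted \cite{FLM}. On the other hand, cutting $S$ along
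the curve gives a surface of genus at least $2$. Its pure mapping class
group, relative to the boundary, has finite abelianization \cite{Ko}, and it
maps into $Z$ with $a$ in the image. Hence $\chi(a)=0$, a contradiction.
\end{proof}

\begin{rem}
We have not shown that $\Mod(S)$ acts properly and coboundedly on a rough
CAT(0) space in the full sense of \cite{BF}. Our metric is weakly geodesic
but is not a length metric, and for $\nu\ge3$ we do not know whether another
choice of metric and paths makes the error in Theorem~\ref{T:two} bounded.
Neither issue affects bolicity.
\end{rem}

\end{document}
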